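\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\medskip}

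\title[A dimension-free Jordan theorem]{A dimension-free Jordan theorem and the universality of the wreath product of a torus by the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite group of unitary matrices is isomorphic to a subgroup of some wreath product $\T\wr\Sy_N$, by an isomorphism that changes the normalized Hilbert--Schmidt distance, all other normalized Schatten distances and the normalized rank distance by at most an absolute factor. It follows that the metric defined by any character of any countable locally finite group is equivalent, with absolute constants, to a pull-back of the metric on the completed wreath product of a torus by the infinite block-diagonal symmetric group. As an application, we show that a group with no non-trivial abelian normal subgroup can be approximated by finite subgroups of unitary groups if and only if it is sofic. We also embed the Schatten $p$-metric of every finite unitary group into $\ell_p$ with bounded distortion.

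\medskip

\emph{Keywords:} character, monomial representation, locally finite group, sofic group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wreath products of a torus by the symmetric groups.}
Let $\T$ be the unit circle and let $\Sy_N$ be the symmetric group of $\X_N=\{1,\ldots,N\}$. We regard $\T\wr\Sy_N=\T^N\rtimes\Sy_N$ as the group of products $t\sigma$ of a diagonal unitary matrix and a permutation matrix. A representation with values in such a group is called \emph{monomial}; the underlying permutation action need not be transitive. The normalized trace of $t\sigma$ is $N^{-1}\sum_{\sigma(x)=x}t(x)$. The aim of this paper is to show that these traces are universal: up to absolute constants, they account for the characters of all finite groups and of all their inductive limits.

\subsubsection{The infinite-dimensional version.}
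Given integers $m_j\ge2$, embed the groups $\T\wr\Sy_{m_1\cdots m_j}$ into one another by $u\mapsto u\oplus\cdots\oplus u$. Nessonov and Ngo \cite{NN} determined the indecomposable characters of the inductive limit. (A \emph{character} is a central positive-definite function equal to $1$ at the identity.) We need only the most basic one.

Let $(X,\nu)$ be the product of the uniform probability spaces $\X_{m_j}$, let $\cR$ be its tail equivalence relation, and let $[\cR]$ be the full group of $\cR$. Put
\begin{equation}\label{eq:phi}
\cN=L^0(X,\T)\rtimes[\cR],\qquad \phi(f,s)=\int_{\Fix(s)}f\,d\nu .
\end{equation}
Then $\phi$ is a character of $\cN$, and $(2-2\re\phi(u^{-1}v))^{1/2}$ is a complete bi-invariant metric in which the above inductive limit is dense. The group $\cN$ is the normalizer of a Cartan subalgebra in the hyperfinite $\mathrm{II}_1$ factor. By Dye's theorem \cite{Dye} it does not depend on the numbers $m_j$.

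\subsection{Characters of inductive limits.}
The theory starts with the work of Thoma \cite{Thoma} and Vershik and Kerov \cite{VK} on the infinite symmetric group. Other limits of symmetric and alternating groups were treated by Leinen and Puglisi \cite{LP}, Dudko and Medynets \cite{DM1,DM2} and Thomas \cite{Thomas}. In these cases, as in \cite{NN}, the characters can be expressed through fixed points of measure-preserving actions, possibly twisted by signs or phases as in \eqref{eq:phi}. Vershik \cite{Vershik} proposed that such a link between characters and non-free actions is a general phenomenon.

Each of these theorems concerns a particular family of groups, and an exact formula of the type \eqref{eq:phi} cannot hold in general. For instance, no multiple of a two-dimensional irreducible representation of $\mathrm{SL}_2(\mathbb F_5)$ is monomial. We shall see that the principle does hold for \emph{all} countable locally finite groups once a bounded multiplicative error in $1-\re\chi$ is allowed.

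\subsection{Finite subgroups of unitary groups.}
Jordan's theorem rests on the fact that, in a finite subgroup of $\U_d$, elements close to the identity in the operator norm commute. Characters, however, measure distance in the normalized Hilbert--Schmidt norm, and there this fact fails: $\Sy_N$ is generated by elements at distance $2/\sqrt N$ from the identity. Our main theorem says that permutations are the only cause of the failure.

The closest earlier result known to us is due to Guralnick and Tiep \cite{GT}, who solved a problem of Koll\'ar and Larsen \cite{KL}. They consider irreducible finite groups generated by elements at a bounded \emph{unnormalized} distance from the scalars. In large dimension such a group is imprimitive, or is essentially an alternating or symmetric group in its standard representation. We impose no condition on generators, and we describe the distances between all elements at all scales. Other uniform consequences of the classification of finite simple groups include the sharp Jordan constants of Collins \cite{Collins}, Green's bound on matrix coefficients \cite{Green}, and the theorem of Nikolov, Schneider and Thom \cite{NST} that a connected Lie group approximable by finite groups is abelian.

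\subsection{Main results.}
For a $d\times d$ matrix $a$ we write $\tr a$ and $\rk a$ for its trace and its rank \emph{divided by $d$}. We put $\|a\|_p=(\tr|a|^p)^{1/p}$, and $\|a\|_\infty$ is the operator norm. For a unitary $u$, a point $z\in\T$ and $t\ge0$, let $\mu_u(z,t)$ be the proportion of eigenvalues $\zeta$ of $u$ with $|\zeta-z|>t$.

\begin{Def}
Unitary matrices $u$ and $v$, possibly of different sizes, are \emph{$C$-comparable}, written $u\sim_Cv$, if
\[
\mu_u(z,Ct)\le C\mu_v(z,t)\quad\text{and}\quad\mu_v(z,Ct)\le C\mu_u(z,t)
\]
for all $z\in\T$ and $t\ge0$. Representations $\pi$ and $\rho$ of a group $G$ are $C$-comparable if $\pi(g)\sim_C\rho(g)$ for all $g\in G$.
\end{Def}

\begin{Th}\label{thm:main}
There is an absolute constant $C$ such that every finite-dimensional unitary representation $\pi$ with finite, or more generally virtually abelian, image is $C$-comparable with a monomial representation $\rho$. In particular, for all $g,h$ and all $1\le p\le\infty$,
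\begin{gather*}
C^{-2}\|\rho(g)-\rho(h)\|_p\le\|\pi(g)-\pi(h)\|_p\le C^2\|\rho(g)-\rho(h)\|_p,\\
C^{-1}\rk(\rho(g)-\rho(h))\le\rk(\pi(g)-\pi(h))\le C\rk(\rho(g)-\rho(h)).
\end{gather*}
\end{Th}

The constant depends neither on the group nor on the dimension, and in the statements below $C$ denotes this constant. One consequence is a version of Jordan's lemma that allows exceptional eigenvalues. The classical lemma is the case in which the right-hand side vanishes.

\begin{Cor}\label{cor:jordan}
If $g,h\in\U_d$ generate a finite group, then for all $z,z'\in\T$
\[
\rk(gh-hg)\le4C^2\big(\mu_g(z,1/C)+\mu_h(z',1/C)\big).
\]
\end{Cor}

Since the constant is absolute, Theorem \ref{thm:main} survives the passage to inductive limits.

\begin{Th}\label{thm:char}
Let $G$ be a group whose finitely generated subgroups are virtually abelian, and let $\chi$ be a character of $G$ whose GNS space is separable. Then there is a homomorphism $\rho\colon G\to\cN$ such that the character $\psi=\phi\circ\rho$ satisfies
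\begin{equation}\label{eq:char}
C^{-3}\big(1-\re z\psi(g)\big)\le1-\re z\chi(g)\le C^3\big(1-\re z\psi(g)\big)
\end{equation}
for all $g\in G$ and $z\in\T$.
\end{Th}

\begin{Rem}
The theorem applies to every character of every countable locally finite group. It implies that the strong closure of any countable locally finite group of unitaries in a tracial von Neumann algebra is bi-Lipschitz isomorphic to a closed subgroup of $\cN$. The group $\cN$ is itself such a closure, so the completion of the group studied in \cite{NN} is universal in this class.
\end{Rem}

The next result concerns metric approximation of groups; definitions are recalled in Section \ref{sect:sofic}. Sofic groups are hyperlinear \cite{ES} and linear sofic \cite{AP}, and the converses were posed as problems in \cite{Pestov} and \cite{AP}. We treat the case in which the approximating matrices generate finite groups.

\begin{Th}\label{thm:sofic}
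Let $\Gamma$ be a countable group.
\begin{enumerate}
\item $\Gamma$ is approximable by finite subgroups of the groups $\GL_d(\mathbb C)$ in the normalized rank metric if and only if it is sofic.
\item $\Gamma$ is approximable by finite subgroups of the groups $\U_d$ in the norm $\|\cdot\|_2$ if and only if it is approximable by the groups $\T\wr\Sy_N$ in this norm. Such a group has an abelian normal subgroup with sofic quotient.
\end{enumerate}
In particular, if $\Gamma$ has no non-trivial abelian normal subgroup, the condition in \textup{(2)} is equivalent to soficity.
\end{Th}

Finally, the Schatten class of exponent $p\neq2,\infty$ does not embed into $L_p$ \cite{McCarthy}, but finite groups do not detect this. Recall that a metric is of \emph{negative type} if its square root embeds isometrically into a Hilbert space.

\begin{Th}\label{thm:embed}
\begin{enumerate}
\item For $1\le p<\infty$, every finite subgroup of $\U_d$ with the metric $\|g-h\|_p$ embeds into $\ell_p$ with distortion at most $4C^4$.
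\item Every bi-invariant metric of negative type on a finite group of exponent $m\ge2$ embeds into $\ell_1$ with distortion $O(\log m)$.
\end{enumerate}
\end{Th}

For abelian groups, part (2) is a theorem of Austin, Naor and Valette \cite{ANV}.

\subsection{Methods.}
Comparability is defined so that direct sums and induction preserve it \emph{with the same constant}. This reduces the problem to primitive groups, however long the chain of inductions is. In a primitive group we locate all elements close to the scalars: they act through a product of symmetric groups, in representations whose Young diagrams have a long first row. A diagram with $k$ boxes below the first row is then replaced by the permutation action on $k$-tuples.

The use of commutators goes back to Jordan, and the analysis of primitive groups through their components and Gluck's bound is in the spirit of \cite{GT}. The deep inputs are the classification of finite simple groups and the character bounds of Gluck and Roichman. No branching rules are used.

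\subsection{Contents.}
Section \ref{sect:prelim} collects the elementary properties of comparability. Section \ref{sect:primitive} treats primitive groups, and Section \ref{sect:main} completes the proof of Theorem \ref{thm:main}. In Section \ref{sect:limits} we pass to inductive limits. Sections \ref{sect:sofic} and \ref{sect:embed} contain the applications, and Section \ref{sect:discussion} discusses the limits of the results. The estimates for symmetric groups are proved in the Appendix.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation.}
Put $[u,v]=uvu^{-1}v^{-1}$. For unitaries $u,v$ of the same size and $z\in\T$ we have
\begin{equation}\label{eq:hs}
\|u-z\|_2^2=2-2\re(\bar z\tr u)
\end{equation}
and $\|[u,v]-1\|_2=\|(u-z)v-v(u-z)\|_2\le2\|u-z\|_2$. Choosing the best $z$ gives
\begin{equation}\label{eq:comm}
1-\re\tr[u,v]\le4(1-|\tr u|).
\end{equation}
We write $\Al_n$ for the alternating group, $V^\lambda$ for the irreducible unitary representation of $\Sy_n$ attached to $\lambda\vdash n$, and $\lambda'$ for the conjugate partition.

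\subsection{Comparable unitaries.}
If $u\sim_Kv$, then $\zeta u\sim_K\zeta v$ for all $\zeta\in\T$, and $u\sim_{K'}v$ for all $K'\ge K$.

\begin{Lm}\label{lem:norms}
If $u\sim_Kv$, then for $z\in\T$ and $0<p<\infty$
\[
\tr|u-z|^p\le K^{p+1}\tr|v-z|^p,\qquad\|u-z\|_\infty\le K\|v-z\|_\infty,\qquad\rk(u-z)\le K\rk(v-z).
\]
\end{Lm}

\begin{proof}
The first inequality follows from $\tr|u-z|^p=\int_0^\infty pt^{p-1}\mu_u(z,t)\,dt$ by a change of variable. For the others take $t=\|v-z\|_\infty$ and $t=0$ in the definition.
\end{proof}

The following criterion is the source of all comparisons in this paper.

\begin{Lm}\label{lem:criterion}
Let $0<c\le1$ and $0\le w\le1$. Suppose that both unitaries $a\in\{u,v\}$ satisfy
\[
\rk(a-1)\le w\quad\text{and}\quad|\tr a|\le1-cw .
\]
Then $u\sim_{16/c}v$.
\end{Lm}

\begin{proof}
Put $t_0=\sqrt c/2$. We claim that
\begin{equation}\label{eq:lower}
\mu_v(z,t_0)\ge cw/8\quad\text{for all }z\in\T .
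\end{equation}
If $w\ge1/2$, then \eqref{eq:hs} gives $c\le\|v-z\|_2^2\le c/4+4\mu_v(z,t_0)$, which suffices. Let $w<1/2$. If $|z-1|>t_0$, then the eigenvalue $1$ is counted and $\mu_v(z,t_0)\ge1/2$. If $|z-1|\le t_0$, we use that only a proportion at most $w$ of the eigenvalues differ from $1$:
\[
2cw\le\|v-1\|_2^2\le(2t_0)^2w+4\mu_v(1,2t_0)\le cw+4\mu_v(z,t_0).
\]
This proves \eqref{eq:lower}.

Let $K=16/c$. By symmetry it is enough to check that $\mu_u(z,Kt)\le K\mu_v(z,t)$. If $t>t_0$, then $Kt>2$ and the left side vanishes. If $|z-1|\le t\le t_0$, the left side is at most $w$, and \eqref{eq:lower} applies. If $t\le t_0$ and $t<|z-1|$, then $\mu_v(z,t)\ge\max\{1-w,cw/8\}\ge c/16$, so the right side is at least $1$.
\end{proof}

\subsection{Direct sums and induction.}

\begin{Lm}\label{lem:induction}
Let $K\ge16$.
\begin{enumerate}
\item Let $u=\bigoplus u_i$ and $v=\bigoplus v_i$, where $u_i\sim_Kv_i$, and where $u_i$ and $v_i$ occupy the same proportion of the respective dimensions. Then $u\sim_Kv$.
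\item Let $H$ be a subgroup of finite index in $G$. If representations $\pi$ and $\rho$ of $H$ are $K$-comparable, then so are $\Ind_H^G\pi$ and $\Ind_H^G\rho$.
\end{enumerate}
\end{Lm}

\begin{proof}
Part (1) holds because $\mu_u$ and $\mu_v$ are averages of the $\mu_{u_i}$ and the $\mu_{v_i}$ with the same weights. For (2), fix $g\in G$. A coset $xH$ fixed by $g$ contributes the comparable summands $\pi(x^{-1}gx)$ and $\rho(x^{-1}gx)$. The cosets moved by $g$, if there are any, together contribute one summand of trace zero on each side. These two summands are $16$-comparable by Lemma \ref{lem:criterion} with $c=w=1$. Now apply (1).
\end{proof}

\section{Elements of large trace in primitive groups}\label{sect:primitive}

\subsection{Auxiliary lemmas.}
Call a partition $\lambda\vdash n$ \emph{long} if $1\le n-\lambda_1\le n/10$. In this case $n\ge10$ and $\lambda\ne\lambda'$, so $V^\lambda$ remains irreducible on $\Al_n$.

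Given long partitions $\lambda^{(i)}\vdash n_i$, $i=1,\ldots,r$, put $k_i=n_i-\lambda^{(i)}_1$. The group $\Sigma=\Sy_{n_1}\times\cdots\times\Sy_{n_r}$ has the representation
\[
\beta=V^{\lambda^{(1)}}\otimes\cdots\otimes V^{\lambda^{(r)}}
\]
and the permutation representation $\beta'$ on the set $\X_{n_1}^{k_1}\times\cdots\times\X_{n_r}^{k_r}$. For $r=0$ both are trivial.

\begin{Lm}\label{lem:tensor}
There is an absolute constant $c_1\in(0,1)$ such that $\beta$ and $\beta'$ are $(16/c_1)$-comparable. Moreover, $\beta(\sigma)$ is a scalar only for $\sigma=1$.
\end{Lm}

\begin{proof}
Let $\sigma=(\sigma_i)$, where $\sigma_i$ moves $s_i$ points. Put $x=\sum k_is_i/n_i$ and $w=\min\{1,x\}$. The normalized rank of $\bigotimes u_i-1$ is at most $\sum\rk(u_i-1)$, and normalized traces multiply. Hence Lemma \ref{lem:sym} gives
\[
\rk(\beta(\sigma)-1)\le w,\qquad|\tr\beta(\sigma)|\le e^{-\gamma x}\le1-\gamma w/2,
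\]
with an absolute constant $\gamma\in(0,1]$. The same bounds hold for $\beta'$, because
\[
\tr\beta'(\sigma)=\prod_i(1-s_i/n_i)^{k_i}\le e^{-x},\qquad\rk(\beta'(\sigma)-1)\le1-\tr\beta'(\sigma)\le x.
\]
Apply Lemma \ref{lem:criterion} with $c_1=\gamma/2$. If $\beta(\sigma)$ is a scalar, then $|\tr\beta(\sigma)|=1$, so $w=0$ and $\sigma=1$.
\end{proof}

A finite group is \emph{quasisimple} if it is perfect and is simple modulo its center. We use the following theorem of Gluck; see \cite{LT} for stronger bounds.

\begin{Prop}[\cite{Gluck}]\label{prop:gluck}
There is an absolute constant $\gamma_0<1$ such that $|\tr W(y)|\le\gamma_0$ for every finite quasisimple group $L$ of Lie type, every non-trivial irreducible representation $W$ of $L$ and every non-central $y\in L$.
\end{Prop}

Let $L$ be finite quasisimple and let $W$ be a faithful irreducible unitary representation of $L$. We call the pair $(L,W)$ \emph{long} if it is isomorphic to $(\Al_n,V^\lambda)$ for a long partition $\lambda$.

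\begin{Lm}\label{lem:gap}
There is an absolute constant $c_2\in(0,1)$ such that, if $(L,W)$ is not long, then $|\tr W(y)|\le1-c_2$ for all non-central $y\in L$.
\end{Lm}

\begin{proof}
A non-central element does not act as a scalar, so finitely many groups $L$ may be disregarded. By the classification of finite simple groups and Proposition \ref{prop:gluck}, we may assume that $L$ is $\Al_n$ or its double cover, with $n\ge10$. Put $\delta=1-|\tr W(y)|$. We show that the pair is long if $\delta$ is below an absolute constant.

The image of $y$ in $\Al_n$ fails to commute with some $3$-cycle; let $x\in L$ be a lift of this $3$-cycle. The image of $[y,x]$ is non-trivial and moves at most six points. So $[y,x]$ is a non-central element of the preimage $L_8$ of the alternating group on some eight points. The group $L_8$ is quasisimple of order at most $8!$, and therefore each $u\in L_8$ is a product of at most $8!$ conjugates of $[y,x]$. By \eqref{eq:hs} and \eqref{eq:comm},
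\[
\|W(u)-1\|_2\le8!\,\sqrt{8\delta}\quad\text{for all }u\in L_8 .
\]
For small $\delta$ this excludes $W(u)=-1$, so $L=\Al_n$. It also shows that the normalized trace of a $3$-cycle has absolute value greater than $\max\{9/10,a\}^{3b}$, where $a$ and $b$ are the constants of Proposition \ref{prop:roichman}.

Choose $\lambda$ such that $W$ occurs in $V^\lambda$. The restriction of $V^\lambda$ to $\Al_n$ is either $W$, or the sum of $W$ and its conjugate under $\Sy_n$. All $3$-cycles are conjugate in $\Al_n$, so they have the same normalized trace in $W$ and in $V^\lambda$. Proposition \ref{prop:roichman} now gives $\max\{\lambda_1,\lambda_1'\}>9n/10$. Since $V^\lambda$ and $V^{\lambda'}$ agree on $\Al_n$, we may assume that $\lambda_1>9n/10$. As $W$ is non-trivial, $\lambda$ is long and $W=V^\lambda$.
\end{proof}

\subsection{The structure theorem.}
An irreducible representation is \emph{primitive} if it is not induced from a proper subgroup. By Clifford's theorem, its restriction to any normal subgroup is a multiple of one irreducible representation. In particular, abelian normal subgroups act by scalars.

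\begin{Prop}\label{prop:primitive}
Put $c_0=c_2/4$, and let $S\subset\U(V)$ be a finite primitive group. There exist long partitions $\lambda^{(1)},\ldots,\lambda^{(r)}$, $r\ge0$, and a unitary identification
\[
V=V^{\lambda^{(1)}}\otimes\cdots\otimes V^{\lambda^{(r)}}\otimes U
\]
under which every $g\in S$ with $|\tr g|>1-c_0$ has the form $z\,\beta(\sigma)\otimes1_U$ with $z\in\T$ and $\sigma\in\Sigma$.
\end{Prop}

\begin{proof}
Let $Z$ be the center of $S$, which consists of scalars. Let $P$ be the Fitting subgroup of $S$, and let $L_1,\ldots,L_q$ be its components, that is, its subnormal quasisimple subgroups. We recall the standard facts \cite[\S31]{Aschbacher}. The components commute with $P$ and with each other, and $S$ permutes them by conjugation. Moreover, the group $F^*=PL_1\cdots L_q$ contains its centralizer in $S$. This centralizer is therefore an abelian normal subgroup, so
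\begin{equation}\label{eq:centralizer}
C_S(F^*)=Z .
\end{equation}

The restriction of $V$ to the normal subgroup $L_1\cdots L_q$ is a multiple of a tensor product $W_1\otimes\cdots\otimes W_q$, where $W_i$ is a faithful irreducible representation of $L_i$. Number the components so that $(L_i,W_i)$ is long exactly for $i\le r$, and identify these pairs with $(\Al_{n_i},V^{\lambda^{(i)}})$. This gives the decomposition of $V$ in the statement. The group $E=L_1\cdots L_r$ spans the algebra $\End(W_1\otimes\cdots\otimes W_r)\otimes1_U$.

Fix $g\in S$ with $|\tr g|>1-c_0$. By \eqref{eq:comm},
\begin{equation}\label{eq:large}
\re\tr[g,x]>1-c_2>0\quad\text{for all }x\in S .
\end{equation}

\step{1}{The element $g$ centralizes $P$.}

If $P$ had nilpotency class $j\ge3$, the $(j-1)$-st term of its lower central series would be a non-central abelian normal subgroup of $S$. Hence $P$ has class at most two, and $[P,P]\subset Z(P)=Z$. For $y\in P\setminus Z$ there is thus $x\in P$ with $xyx^{-1}=\zeta y$, where $\zeta\ne1$ is a scalar. It follows that $\tr y=0$.

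Now let $x\in P$. By \eqref{eq:large}, the element $[g,x]\in P$ has non-zero trace, so it is a scalar $\zeta$. Then $g^{-1}$ is conjugate to $\zeta g^{-1}$. Since $\tr g\ne0$, we get $\zeta=1$.

\step{2}{The element $g$ normalizes every component.}

Suppose that $gL_ig^{-1}=L_j$ with $j\ne i$. Since $\dim W_i>1$, Burnside's theorem \cite[Theorem 3.15]{Isaacs} provides $x\in L_i$ with $\tr W_i(x)=0$. Then
\[
\tr[g,x]=\tr W_j(gxg^{-1})\cdot\tr W_i(x^{-1})=0,
\]
contrary to \eqref{eq:large}.

\step{3}{The element $g$ centralizes $L_i$ for $i>r$.}

For $x\in L_i$ the commutator $[g,x]$ lies in $L_i$. It is central in $L_i$ by \eqref{eq:large} and Lemma \ref{lem:gap}. Hence $x\mapsto[g,x]$ is a homomorphism from the perfect group $L_i$ to its center, and so is trivial.

\step{4}{The element $g$ has the required form.}

Let $H$ be the group of all elements of $S$ that centralize $P$ and $L_{r+1},\ldots,L_q$ and normalize each of $L_1,\ldots,L_r$. Conjugation by $S$ preserves the set of long components, so $H$ is normal in $S$. It contains $E$ and $Z$, and it contains $g$ by Steps 1--3.

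Since $\operatorname{Aut}(\Al_n)=\Sy_n$ for $n\ge7$, conjugation on $L_1,\ldots,L_r$ defines a homomorphism $\sigma\colon H\to\Sigma$. For $x\in H$ put
\[
\tilde x=\beta(\sigma(x))\otimes1_U,\qquad h(x)=\tilde x^{-1}x .
\]
The operator $h(x)$ commutes with $E$, so it lies in $1\otimes\End(U)$ and commutes with every $\tilde y$. Consequently $h$ is a homomorphism. It is trivial on $E$ and is the identity map on $Z$.

For $x,y\in H$, all coordinates of $\sigma([x,y])$ are even permutations. Hence $[x,y]\in EZ$ by \eqref{eq:centralizer}, and $[h(x),h(y)]$ is a scalar. Also $\tr g=\tr\tilde g\cdot\tr h(g)$, so $\tr h(g)\ne0$. As in Step 1, this forces $h(g)$ to commute with all $h(x)$. It therefore commutes with all $x=\tilde xh(x)$, $x\in H$.

Finally, $h(g)=\tilde g^{-1}g$ lies in the algebra spanned by $H$, because $\tilde g^{-1}$ lies in the span of $E$. So $h(g)$ is central in this algebra. Since $V|_H$ is a multiple of one irreducible representation, the center consists of scalars. Thus $g=z\tilde g$ with $z\in\T$.
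\end{proof}

\section{Comparison with monomial representations}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $C=16/\min\{c_0,c_1\}$. Replacing the group by its image, we may assume that $\pi$ is a representation of a virtually abelian group $G$.

\step{1}{The theorem holds if $\pi$ is primitive.}

An abelian normal subgroup of finite index acts by scalars, so the group $\widehat S=\T\cdot\pi(G)$ is finite modulo $\T$. Its elements of determinant one form a finite primitive group $S$ with $\widehat S=\T S$. It suffices to find a monomial representation of $\widehat S$ comparable with the tautological one.

Let $S_0$ be generated by the elements $g\in\widehat S$ with $|\tr g|>1-c_0$. It is a normal subgroup containing $\T$, so it has finite index. By Proposition \ref{prop:primitive}, every element of $S_0$ has the form $z\,\beta(\sigma)\otimes1_U$. By Lemma \ref{lem:tensor}, the pair $(z,\sigma)$ is unique, and
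\[
\rho_0\big(z\,\beta(\sigma)\otimes1_U\big)=z\,\beta'(\sigma)
\]
is a monomial representation of $S_0$ with $\rho_0(g)\sim_Cg$. The representation $\rho=\Ind_{S_0}^{\widehat S}\rho_0$ is again monomial.

If $g\in S_0$, then $\rho(g)$ is a direct sum of the matrices $\rho_0(x^{-1}gx)$. Each of them is $C$-comparable with $x^{-1}gx$, which has the same eigenvalues as $g$. So $\rho(g)\sim_Cg$ by Lemma \ref{lem:induction}(1).

If $g\notin S_0$, then $\tr\rho(g)=0$ and $|\tr g|\le1-c_0$. So $\rho(g)\sim_Cg$ by Lemma \ref{lem:criterion} with $w=1$.

\step{2}{The theorem holds if $\pi$ is irreducible.}

By induction on the dimension, $\pi$ is induced from a primitive representation of a subgroup of finite index. Apply Step 1 to that representation and then Lemma \ref{lem:induction}(2). A representation induced from a monomial one is monomial.

\step{3}{The general case.}

Write $\pi=\bigoplus\pi_i$ with $\pi_i$ irreducible, and let $\rho_i$ be given by Step 2. Choose positive integers $a_i$ such that $a_i\dim\rho_i/\dim\pi_i$ does not depend on $i$. By Lemma \ref{lem:induction}(1), $\rho=\bigoplus\rho_i^{\oplus a_i}$ is $C$-comparable with $\pi$. The two displayed inequalities of the theorem follow from Lemma \ref{lem:norms}, applied to $g^{-1}h$.
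\end{proof}

For a monomial matrix $u=t\sigma$, let $m(u)$ be the proportion of points moved by $\sigma$. Thus $u$ is the direct sum of a diagonal matrix and a block of trace zero, and this block occupies the proportion $m(u)$ of the dimension.

\begin{proof}[Proof of Corollary \ref{cor:jordan}]
A unitary $v$ of trace zero satisfies $2=\|v-z\|_2^2\le1+4\mu_v(z,1)$. Hence $m(u)\le4\mu_u(z,1)$ for every monomial $u$ and every $z\in\T$.

Apply Theorem \ref{thm:main} to $\langle g,h\rangle$, and put $u=\rho(g)$, $v=\rho(h)$. The matrix $uv-vu$ kills every basis vector whose index is fixed by both permutations. Therefore
\[
\rk(gh-hg)\le C\rk(uv-vu)\le C\big(m(u)+m(v)\big)\le4C\big(\mu_u(z,1)+\mu_v(z',1)\big).
\]
It remains to note that $\mu_u(z,1)\le C\mu_g(z,1/C)$ and $\mu_v(z',1)\le C\mu_h(z',1/C)$.
\end{proof}

\section{Characters of inductive limits}\label{sect:limits}

\begin{proof}[Proof of Theorem \ref{thm:char}]
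Assume first that $G$ is countable. Write it as the union of an increasing chain of virtually abelian subgroups $H_j$.

\step{1}{There are monomial representations $\rho_j$ of $H_j$ such that $\psi(g)=\lim_j\tr\rho_j(g)$ exists for all $g\in G$ and satisfies \eqref{eq:char}.}

The indecomposable characters of $H_j$ are normalized traces of finite-dimensional irreducible representations. By the Krein--Milman theorem, $\chi|_{H_j}$ is a pointwise limit of rational convex combinations of them. A diagonal argument gives finite-dimensional unitary representations $\pi_j$ of $H_j$ with $\tr\pi_j(g)\to\chi(g)$ for all $g\in G$.

Let $\rho_j\colon H_j\to\T\wr\Sy_{N_j}$ be given by Theorem \ref{thm:main}. By \eqref{eq:hs} and Lemma \ref{lem:norms} with $p=2$, the functions $\tr\pi_j$ and $\tr\rho_j$ satisfy \eqref{eq:char} on $H_j$. Pass to a subsequence along which $\tr\rho_j$ converges pointwise.

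\step{2}{There are a probability-measure-preserving action of $G$ on a standard space $(Y,\eta)$ and a cocycle $c\colon G\times Y\to\T$ with $\psi(g)=\int_{\Fix(g)}c(g,y)\,d\eta(y)$.}

Write $\rho_j(g)e_x=c_j(g,x)e_{gx}$. For $g\in H_j$ choose a colouring $\kappa_j(g,\cdot)\colon\X_{N_j}\to\{0,1,2,3\}$ that vanishes exactly at the fixed points of $g$ and satisfies $\kappa_j(g,gx)\ne\kappa_j(g,x)$ at all other points. This is possible because every cycle can be properly coloured with three colours.

Let $G$ act on the compact space $Y=(\T\times\{0,1,2,3\})^{G\times G}$ by $(ky)(g,h)=y(g,hk)$. Denote the two components of $y(g,1)$ by $c(g,y)$ and $\kappa(g,y)$. For $x\in\X_{N_j}$ define $y_x\in Y$ by
\[
y_x(g,h)=\big(c_j(g,hx),\kappa_j(g,hx)\big)\quad\text{if }g,h\in H_j,
\]
and by $y_x(g,h)=(1,0)$ otherwise. The map $x\mapsto y_x$ is $H_j$-equivariant. So the image $\eta_j$ of the uniform measure is $H_j$-invariant, and a weak limit point $\eta$ of the $\eta_j$ is $G$-invariant.

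For $g,h\in H_j$, every point $y=y_x$ satisfies the closed conditions
\begin{gather*}
c(gh,y)=c(g,hy)\,c(h,y),\\
\kappa(g,y)=0\ \Rightarrow\ gy=y,\qquad\kappa(g,y)\ne0\ \Rightarrow\ \kappa(g,gy)\ne\kappa(g,y).
\end{gather*}
They therefore hold $\eta$-almost everywhere for all $g,h\in G$. Thus $c$ is a cocycle, and $\Fix(g)$ agrees up to a null set with the clopen set $\{\kappa(g,\cdot)=0\}$. The integral of $c(g,\cdot)$ over this clopen set with respect to $\eta_j$ equals $\tr\rho_j(g)$. The formula follows in the limit.

\step{3}{The character $\psi$ is a pull-back of $\phi$.}

Multiplying $Y$ by an interval with trivial action, we may assume that $\eta$ has no atoms. The group $G$ is amenable, so its orbit relation is hyperfinite modulo a null set \cite{OW}. A hyperfinite measure-preserving relation on a non-atomic standard probability space is contained in an ergodic hyperfinite one \cite[Section 5]{Kechris}, and the latter is isomorphic to $\cR$ \cite{Dye}. We may therefore assume that $(Y,\eta)=(X,\nu)$ and that $G$ acts by elements of $[\cR]$.

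Put $\rho(g)=(f_g,g)$, where $f_g(x)=c(g,g^{-1}x)$. By the cocycle identity, $\rho\colon G\to\cN$ is a homomorphism, and $\phi\circ\rho=\psi$.

\step{4}{The general case.}

Since the GNS space is separable, $G$ has a countable subgroup $G_0$ that is dense for the bi-invariant pseudometric $(2-2\re\chi(g^{-1}h))^{1/2}$. By \eqref{eq:char}, the homomorphism $G_0\to\cN$ constructed above is Lipschitz. As $\cN$ is complete, it extends to a homomorphism of $G$, and \eqref{eq:char} extends by continuity.
\end{proof}

\begin{Rem}
Minimizing over $z$ in \eqref{eq:char} shows that $1-|\chi|$ and $1-|\psi|$ also agree up to the factor $C^3$. If $\chi$ is continuous for a group topology on $G$, then so is $\rho$.
\end{Rem}

\section{An application: sofic groups}\label{sect:sofic}

Let $K_j$ be groups with uniformly bounded bi-invariant metrics. Their \emph{metric ultraproduct} is the quotient of $\prod_jK_j$ by the sequences whose distance to the identity tends to zero along a fixed free ultrafilter. A countable group is \emph{approximable} by a class of such groups if it embeds into a metric ultraproduct of members of the class. It is \emph{sofic} if it is approximable by the groups $\Sy_N$ with the normalized Hamming metric $m(\sigma^{-1}\tau)$; see \cite{ES,Pestov}. Uniformly bi-Lipschitz embeddings of the groups $K_j$ induce an embedding of their ultraproduct.

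\begin{Prop}\label{prop:rank}
Every finite subgroup $G\subset\GL_d(\mathbb C)$ has an action on a finite set such that the proportion $q(g)$ of points moved by $g$ satisfies
\[
(2C)^{-1}q(g)\le\rk(g-1)\le Cq(g).
\]
\end{Prop}

\begin{proof}
After a conjugation $G$ is unitary; let $\rho\colon G\to\T\wr\Sy_N$ be given by Theorem \ref{thm:main}. It is a direct sum of representations induced from one-dimensional representations of subgroups. So we may assume that its non-zero matrix entries are $|G|$-th roots of unity. Then $G$ permutes the vectors $\zeta e_x$ with $\zeta^{|G|}=1$, and $q(g)$ is the proportion of $x$ with $\rho(g)e_x\ne e_x$.

Each such $x$ that is fixed by the underlying permutation contributes $1$ to the unnormalized rank of $\rho(g)-1$. A cycle of length $l\ge2$ contributes $l-1$ or $l$. Hence $q(g)/2\le\rk(\rho(g)-1)\le q(g)$, and the claim follows from Theorem \ref{thm:main}.
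\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sofic}]
(1) One implication is Proposition \ref{prop:rank}. The other follows from the inequalities $m(\sigma)/2\le\rk(\sigma-1)\le m(\sigma)$ for permutation matrices.

(2) By Theorem \ref{thm:main}, a metric ultraproduct of finite unitary groups embeds into a metric ultraproduct of groups $\T\wr\Sy_{N_j}$. Conversely, the latter does not change if its $j$-th factor is replaced by the finite subgroup of matrices whose non-zero entries are $j$-th roots of unity.

For $u=t\sigma$ we have
\[
2m(u)\le\|u-1\|_2^2,\qquad\|u-t\|_2^2=2m(u).
\]
By the inequality, the maps $u\mapsto\sigma$ induce a homomorphism from the ultraproduct of the groups $\T\wr\Sy_{N_j}$ to the ultraproduct of the groups $\Sy_{N_j}$. By the equality, every element of its kernel is represented by a sequence of diagonal matrices. So the kernel is abelian, and its intersection with $\Gamma$ is the required normal subgroup.

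Finally, $\|\sigma-1\|_2^2=2m(\sigma)$ for permutation matrices, so every sofic group satisfies the condition in (2).
\end{proof}

\section{An application: embeddings of invariant metrics}\label{sect:embed}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
(1) For an $N\times N$ matrix $a$ put $|a|_p=(N^{-1}\sum_{x,y}|a_{xy}|^p)^{1/p}$. This is a multiple of the norm of $\ell_p^{N^2}$. If $u$ is a diagonal unitary, then $|u-1|_p=\|u-1\|_p$. If $u$ is monomial with zero diagonal, then $|u-1|_p=2^{1/p}$ and $1=|\tr(u-1)|\le\|u-1\|_p\le2$. Splitting a monomial matrix $u$ into these two parts, we get
\[
\tfrac12\|u-1\|_p\le|u-1|_p\le2\|u-1\|_p .
\]
Both norms are invariant under multiplication by monomial unitaries, so the same holds for $u-v$ with $u$ and $v$ monomial. By Theorem \ref{thm:main}, the map $g\mapsto\rho(g)$ into $\ell_p^{N^2}$ has distortion at most $4C^4$.

(2) Let $L(g)$ be the distance from $g$ to the identity. This is a conditionally negative definite class function, so its Fourier coefficients at the non-trivial irreducible representations $\omega$ are non-positive. Since $L$ is real and $L(1)=0$, there are $a_\omega\ge0$ with
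\[
L(g)=\sum_\omega a_\omega\big(1-\re\tr\omega(g)\big)=\tfrac12\sum_\omega a_\omega\|\omega(g)-1\|_2^2 .
\]
Put $L_1(g)=\sum_\omega a_\omega\|\omega(g)-1\|_1$. Then $L\le L_1$. By part (1), applied to each $\omega$, the metric $L_1(g^{-1}h)$ embeds into $\ell_1$ with distortion at most $4C^4$.

To bound $L_1$ from above we average over powers, as in \cite{ANV}. Let $\zeta=e^{i\theta}\ne1$ be an $m$-th root of unity, so that $2\pi/m\le|\theta|\le\pi$. There are at least $\pi/(2|\theta|)$ integers $k$ with $1\le k\le\pi/|\theta|$. Each of them satisfies $k\le m$ and $|\zeta^k-1|\ge2k|\theta|/\pi$. Hence
\[
|\zeta-1|\le|\theta|\le\frac\pi2\sum_{k=1}^mk^{-2}|\zeta^k-1|^2 .
\]
Apply this to the eigenvalues of each $\omega(g)$. The triangle inequality $L(g^k)\le kL(g)$ then gives
\[
L_1(g)\le\pi\sum_{k=1}^mk^{-2}L(g^k)\le\pi(1+\log m)L(g).\qedhere
\]
\end{proof}

\section{Discussion of the general case}\label{sect:discussion}

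The hypothesis of Theorem \ref{thm:main} cannot be weakened, since comparable representations have the same kernel and monomial groups are virtually abelian. The torus cannot be omitted either. Permutation matrices satisfy $\|\sigma^k-1\|_2\le\|\sigma-1\|_2$ for all $k$, and this fails by an unbounded factor for the scalars $e^{2\pi i/m}$.

Theorem \ref{thm:char} determines the metric of a character up to an absolute factor. It is not a classification, and it places no restriction on characters whose absolute value is at most $1/2$, say, away from the identity.

Two questions remain open here. We do not know whether Theorem \ref{thm:char} holds for all countable amenable groups. Nor do we know whether every group approximable by the groups $\T\wr\Sy_N$ is sofic. By Theorem \ref{thm:sofic}, this is the only obstacle to proving that every group approximable by finite unitary groups is sofic.

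\appendix

\section{Supplementary material}

\subsection{Characters and representations of the symmetric group.}
We use the following bound of Roichman.

\begin{Prop}[{\cite[Theorem 1]{Roichman}}]\label{prop:roichman}
There are absolute constants $a\in(0,1)$ and $b>0$ such that, for $n>4$, for $\lambda\vdash n$ and for every $\sigma\in\Sy_n$ moving $s$ points,
\[
|\tr V^\lambda(\sigma)|\le\max\{\lambda_1/n,\ \lambda_1'/n,\ a\}^{bs}.
\]
\end{Prop}

\begin{Lm}\label{lem:sym}
There is an absolute constant $\gamma\in(0,1]$ with the following property. If $\lambda\vdash n$ is long, $k=n-\lambda_1$, and $\sigma\in\Sy_n$ moves $s$ points, then
\[
|\tr V^\lambda(\sigma)|\le e^{-\gamma ks/n},\qquad\rk(V^\lambda(\sigma)-1)\le ks/n .
\]
\end{Lm}

\begin{proof}
We have $\lambda_1'\le k+1\le\lambda_1$, as well as $\lambda_1/n\le e^{-k/n}$ and $a\le a^{k/n}$. So the first inequality follows from Proposition \ref{prop:roichman} with $\gamma=\min\{1,b,b\log(1/a)\}$.

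For the second we may assume that $s\ge2$. We use the spectral gap of random transpositions \cite{DS}. The sum of all transpositions of $\Sy_s$ acts on $V^\xi$, $\xi\vdash s$, by the sum of the contents of the boxes of $\xi$. This number is $\binom s2$ for $\xi=(s)$. For every other $\xi$ it is at most $\binom s2-s$, its value at $(s-1,1)$.

Let $B$ be the set of points moved by $\sigma$. Let $Q$ be the orthogonal projection onto the vectors of $V^\lambda$ fixed by all permutations of $B$. The gap gives the operator inequality
\begin{equation}\label{eq:gap}
s(1-Q)\le\sum_{\{i,j\}\subset B}\big(1-V^\lambda((i\,j))\big).
\end{equation}
List the $k$ boxes of $\lambda$ below the first row, row by row. The $j$-th of them has content at least $-j$. So the normalized trace of a transposition in $V^\lambda$ is at least
\[
\binom n2^{-1}\left(\binom{n-k}2-\binom{k+1}2\right)=1-\frac{2k}{n-1}.
\]
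Since $\sigma$ acts trivially on the range of $Q$, taking traces in \eqref{eq:gap} yields
\[
\rk(V^\lambda(\sigma)-1)\le\tr(1-Q)\le\frac{(s-1)k}{n-1}\le\frac{ks}n.\qedhere
\]
\end{proof}

\end{document}
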